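\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{mainth}{Theorem}
\renewcommand{\themainth}{\Alph{mainth}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hJ}{\widehat{J}}
\newcommand{\hP}{\widehat{\Psi}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
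\DeclareMathOperator{\sgn}{sgn}

\title[A nonconvex Chebyshev set]{A nonconvex Chebyshev set in Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The method of alternating projections is well defined as soon as the two sets are Chebyshev, that is, every point of the space has exactly one nearest point in each of them. Its theory of convergence and stability, including the recent characterization of regularity by Battistoni, Daniilidis, De Bernardi and Miglierina, is developed for convex sets. Whether this is a restriction is the Chebyshev set problem, which goes back to work of Efimov, Stechkin and Klee around 1960. In this work we solve it: every infinite-dimensional Hilbert space contains a bounded nonconvex set in which each point of the space has exactly one nearest point and exactly one farthest point. This also settles the farthest point problem in the negative. The construction is explicit, and it yields counterexamples to both problems in $\ell_p$ for every $1<p<\infty$.
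\end{abstract}

\maketitle

\noindent\textit{Keywords.} Chebyshev set, metric projection, farthest point problem, Klee cavern, alternating projections, regularity.

\tableofcontents

\section{Introduction}

\noindent Let $A$ and $B$ be closed subsets of a real Hilbert space $\H$ with $A\cap B\neq\emptyset$. The method of alternating projections looks for a common point by choosing $a_0\in\H$ and setting
\begin{equation}\label{eq:AP}
b_n=P_B(a_{n-1})\qquad\text{and}\qquad a_n=P_A(b_n)\qquad(n\in\N),
\end{equation}
where $P_C(x)$ is the point of $C$ nearest to $x$. The two projections are well-defined maps on $\H$ exactly when both sets have the first of the following properties.

\begin{definition}[Chebyshev and uniquely remotal sets]
A nonempty subset $C$ of a normed space $X$ is a \emph{Chebyshev set} if, for every $x\in X$, the function $c\mapsto\|x-c\|$ attains its minimum over $C$ at exactly one point. It is \emph{uniquely remotal} if, for every $x\in X$, this function attains its maximum over $C$ at exactly one point.
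\end{definition}

\noindent Nonempty closed convex subsets of $\H$ are Chebyshev, and for them the behaviour of~\eqref{eq:AP} is governed by regularity. An intersecting pair $(A,B)$ is \emph{regular} if $\dist(x_n,A\cap B)\to0$ whenever both $\dist(x_n,A)$ and $\dist(x_n,B)$ tend to $0$. Bauschke and Borwein \cite[Theorem~3.7]{BB} proved that for a regular pair of convex sets the iterates converge in norm to a point of $A\cap B$. De Bernardi and Miglierina \cite{DM} showed that if, in addition, $A\cap B$ is bounded, then the pair is \emph{$d$-stable}: the distance of the iterates from $A\cap B$ still tends to $0$ when the $n$-th step uses closed convex sets $A_n$, $B_n$ converging to $A$, $B$ in the Attouch--Wets sense. Recently, Battistoni, Daniilidis, De Bernardi and Miglierina \cite{BDDM} proved the converse implication.

\smallskip
It is natural to ask whether these results hold for all pairs for which the method is defined. By Proposition~\ref{prop:AP} below, this amounts to the classical open question about metric projections.

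\begin{problem}[Chebyshev set problem]\label{pb:cheb}
Is every Chebyshev subset of a Hilbert space convex?
\end{problem}

\noindent It has an equally well-known companion, which has been open for general normed spaces as well as for Hilbert spaces.

\begin{problem}[farthest point problem]\label{pb:far}
Is every uniquely remotal subset of a normed space a singleton?
\end{problem}

\noindent In Euclidean spaces, Problem~\ref{pb:cheb} has a positive answer, which goes back to Bunt \cite{Bunt} and Motzkin \cite{Motzkin}. In infinite dimensions, a Chebyshev set is known to be convex if it is approximatively compact (Efimov and Stechkin \cite{ES}), if it is weakly closed (Klee \cite{Klee61}), or if its metric projection is continuous (Vlasov and Asplund, see \cite{Asplund,BV}). Klee \cite{Klee61} linked the two problems by an inversion argument of Ficken, and later conjectured that some Hilbert space, possibly nonseparable, contains a nonconvex Chebyshev set \cite{Klee67}. Asplund \cite{Asplund} showed that there would then be a \emph{Klee cavern}, that is, a Chebyshev set whose complement is nonempty, bounded and convex.

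The closest earlier result is the example of Johnson \cite{Johnson}, corrected by Jiang \cite{Jiang} and reworked by Balaganskii and Vlasov \cite{BV}. It is a nonconvex Chebyshev set in the \emph{incomplete} inner product space of finitely supported sequences. To the best of our knowledge, no example was known in a Hilbert space. We refer to \cite{BV,Borwein,FM,HU} for surveys.

\smallskip
The aim of this paper is to show that both problems have a negative answer, already in the separable Hilbert space.

\begin{mainth}\label{th:A}
Every infinite-dimensional Hilbert space contains a bounded nonconvex set which is both Chebyshev and uniquely remotal.
\end{mainth}

\noindent The same construction works in $\ell_p$, and gives examples arbitrarily close to the unit ball and to its exterior.

\begin{mainth}\label{th:B}
Let $1<p<\infty$ and $0<\epsilon<1$. The space $\ell_p$ contains a Chebyshev set $C$ and a uniquely remotal set $K$ such that
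\[
\{w:\|w\|\geq1+\epsilon\}\subset C\subset\{w:\|w\|\geq1\},\qquad
\{w:\|w\|\leq1-\epsilon\}\subset K\subset\{w:\|w\|\leq1\}.
\]
If $p=2$, then $C$ can be chosen to be a Klee cavern.
\end{mainth}

\begin{corollary}\label{cor:main}
For a Hilbert space $\H$, the following are equivalent:
\begin{enumerate}
\item every Chebyshev subset of $\H$ is convex;
\item for every regular intersecting pair $(A,B)$ of Chebyshev sets and every $a_0\in\H$, the sequence in~\eqref{eq:AP} satisfies $\dist(a_n,A\cap B)\to0$;
\item $\H$ is finite-dimensional.
\end{enumerate}
\end{corollary}

\noindent Thus, for Chebyshev sets, regularity does not imply $d$-stability, and it does not even ensure that the unperturbed method finds a solution.

\smallskip
Let us outline the idea. The sets are obtained by perturbing the unit sphere with an explicit penalty $\Psi$, see~\eqref{eq:Psi} and~\eqref{eq:CK}. Once the signs of the coordinates of $w$ are fixed, the nearest point problem is a convex program in the masses $|w_v|^p$. This change of variables is a familiar form of hidden convexity, see \cite{BT}. Two difficulties remain: the sign of $w_v$ is undetermined when $x_v=0$, and mass may be lost at infinity along a minimizing sequence.

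We index the coordinates by a tree in which every node has infinitely many children. A negative coordinate is always penalized, which settles the signs; Johnson's example also relies on treating the two signs of a coordinate differently. However, the penalty can be made arbitrarily small by placing mass on remote children of the node, so that the two signs never compete. Finally, a sufficiently remote child is slightly more effective for this purpose than mass lost at infinity, and this forces the minimum to be attained.

\smallskip
The paper is organized as follows. In Section~\ref{sec:prelim} we define the penalty and a compact convex set of flows on the tree. In Section~\ref{sec:main}, two key lemmas (Lemma~\ref{lem:leak} and Lemma~\ref{lem:escape}) show that optimal flows lose no mass. They lead to an existence and uniqueness result (Proposition~\ref{prop:unique}), from which we derive first Theorem~\ref{th:B} and then Theorem~\ref{th:A}. Section~\ref{sec:problems} contains remarks and open questions.

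\section{Notation and preliminaries}\label{sec:prelim}

All spaces are real, $\N=\{1,2,\dots\}$, and $p\in(1,\infty)$ is fixed. For $t\in\R$ we write $t^+=\max\{t,0\}$ and $t^-=\max\{-t,0\}$. The function $t\mapsto(t^+)^2$ is convex and nondecreasing, and its derivative is $2$-Lipschitz. Hence
\begin{equation}\label{eq:smooth}
\big((t+s)^+\big)^2\leq(t^+)^2+2t^+s+s^2\qquad(t,s\in\R).
\end{equation}

\subsection{The tree and the penalty}
Let $\T$ be the countable set of all finite sequences of positive integers. Its elements are called \emph{nodes}, and the empty sequence $o$ is the \emph{root}. The length of $v$ is denoted by $|v|$. The \emph{children} of $v$ are the nodes $vi$ obtained by appending $i\in\N$ to $v$. We write $u\succeq v$ if $v$ is an initial segment of $u$, possibly equal to $u$. To $v=(v_1,\dots,v_d)$ we assign the weight $\omega_v=4^{-(v_1+\dots+v_d)}$, so that
\begin{equation}\label{eq:weights}
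\omega_{vi}=4^{-i}\omega_v\qquad\text{and}\qquad
\sum_{v\in\T}\sum_{n\in\N}\omega_{vn}=\sum_{v\neq o}\omega_v=\sum_{d\geq1}3^{-d}=\frac12 .
\end{equation}

We identify $\ell_p$ with $\ell_p(\T)$ and denote its canonical basis by $\{e_v\}_{v\in\T}$. For $w\in\ell_p(\T)$, $v\in\T$ and $n\in\N$, put
\[
f_v(w)=\sum_{u\succeq v}|w_u|^p,\qquad
D_{v,n}(w)=(w_v^-)^p-\sum_{i\geq n}\Big(1+\frac1i\Big)f_{vi}(w).
\]
The \emph{penalty} is the function
\begin{equation}\label{eq:Psi}
\Psi(w)=\sum_{v\neq o}\omega_v\,f_v(w)^2+\sum_{v\in\T}\sum_{n\in\N}\omega_{vn}\,\big(D_{v,n}(w)^+\big)^2 .
\end{equation}

\begin{fact}\label{fact:Psi}
For every $w\in\ell_p(\T)$ we have $0\leq\Psi(w)\leq\|w\|^{2p}$. Moreover, $w_v<0$ if and only if $D_{v,n}(w)>0$ for some $n\in\N$.
\end{fact}

\begin{proof}
The first assertion follows from~\eqref{eq:weights}, since $f_v(w)$ and $D_{v,n}(w)$ are at most $\|w\|^p$. For the second, note that $\sum_i f_{vi}(w)<\infty$, so $D_{v,n}(w)$ increases to $(w_v^-)^p$ as $n\to\infty$.
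\end{proof}

\subsection{Flows}
We shall replace vectors by distributions of mass on the tree in which losses are allowed.

\begin{definition}[flow]
A \emph{flow} is a pair $\mu=(m,f)\in[0,2]^\T\times[0,2]^\T$ such that
\[
\lambda_v:=f_v-m_v-\sum_{i\in\N}f_{vi}\geq0\qquad\text{for every }v\in\T.
\]
The set of all flows is denoted by $\F$.
\end{definition}

\noindent One should think of $f_v$ as the mass entering the node $v$, of $m_v$ as the mass kept at $v$, and of $\lambda_v$ as the \emph{leak} at $v$. The set $\F$ is convex. It is compact in the product topology, since it is defined by the closed conditions $m_v+\sum_{i\leq n}f_{vi}\leq f_v$. By induction on $d>|v|$,
\begin{equation}\label{eq:balance}
f_v=\sum_{u\succeq v,\ |u|<d}(m_u+\lambda_u)+\sum_{u\succeq v,\ |u|=d}f_u .
\end{equation}
In particular, $\sum_v m_v\leq f_o\leq2$, and the sequence $L_d=\sum_{|u|=d}f_u$ is nonincreasing.

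We call $\mu$ \emph{lossless} if $\sum_v m_v=f_o$. By~\eqref{eq:balance}, this happens exactly when all leaks vanish and $L_d\to0$. In that case $f_v=\sum_{u\succeq v}m_u$ for every $v$.

For a flow $\mu$ we define
\begin{equation}\label{eq:D}
D_{v,n}(\mu)=m_v-\lambda_v-\sum_{i\geq n}\Big(1+\frac1i\Big)f_{vi}.
\end{equation}

\begin{fact}\label{fact:D}
Each $D_{v,n}$ is a continuous affine function on $\F$, and $D_{v,n}(\mu)\leq m_v\leq2$.
\end{fact}

\begin{proof}
Substituting the definition of $\lambda_v$ gives
\[
D_{v,n}(\mu)=2m_v-f_v+\sum_{i<n}f_{vi}-\sum_{i\geq n}\frac{f_{vi}}{i}.
\]
The last series converges uniformly on $\F$, because $\sum_i f_{vi}\leq2$. The inequality is clear from~\eqref{eq:D}.
\end{proof}

\subsection{Lagrange multipliers}
We need the following standard result, which involves no topology on the domain.

\begin{fact}[{see, e.g., \cite[\S8.3, Theorem~1]{Luenberger}}]\label{fact:Lagrange}
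Let $\varphi$ and $\gamma$ be real-valued concave functions on a convex subset $\Omega$ of a vector space. Assume that $\gamma$ is positive at some point and that $V=\sup\{\varphi(\mu):\mu\in\Omega,\ \gamma(\mu)\geq0\}$ is finite. Then there is $\Lambda\geq0$ such that $\varphi+\Lambda\gamma\leq V$ on $\Omega$.
\end{fact}

\section{Main Results}\label{sec:main}

We shall treat nearest points, farthest points and maximizers of linear functionals at the same time, by means of the following notion.

\begin{definition}[admissible kernel]
A function $k\colon\R^2\to\R$ is an \emph{admissible kernel} if:
\begin{enumerate}
\item[(K1)] $k(-a,-s)=k(a,s)$; moreover $k(a,s)=0$ if $as=0$, and $k(a,s)<0$ if $as<0$;
\item[(K2)] for every $a>0$, the function $m\mapsto k(a,m^{1/p})$ is continuous, concave and strictly increasing on $[0,\infty)$;
\item[(K3)] for every $\delta>0$ there is $c_\delta$ such that $|k(a,s)|\leq\delta|s|^p+c_\delta|a|^p$ for all $a,s\in\R$.
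\end{enumerate}
\end{definition}

\noindent The kernels that we use are
\[
k_{\rm near}(a,s)=|a|^p+|s|^p-|s-a|^p\qquad\text{and}\qquad
k_{\rm far}(a,s)=|s+a|^p-|a|^p-|s|^p.
\]
For $p=2$ both are equal to $2as$. Property (K1) is immediate. For $a,m>0$, the derivatives of the functions in (K2) are, respectively,
\[
1-\sgn\big(1-am^{-1/p}\big)\,\big|1-am^{-1/p}\big|^{p-1}
\qquad\text{and}\qquad
\big(1+am^{-1/p}\big)^{p-1}-1 .
\]
Both are positive and decreasing in $m$. Property (K3) follows from Young's inequality and the estimate $\big||s\pm a|^p-|s|^p\big|\leq p|a|(|s|+|a|)^{p-1}$.

\smallskip
Until the end of the proof of Proposition~\ref{prop:unique}, we fix:
\begin{itemize}
\item a vector $x\in\ell_p(\T)$, an admissible kernel $k$ and a number $\theta\in\R$;
\item a compact interval $I\subset[0,2]$, possibly reduced to a point;
\item an affine function $\beta\colon\R\to\R$ which is injective on $I$ and positive at some point of $I$.
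\end{itemize}
With $J(w)=\sum_v k(x_v,w_v)+\theta\|w\|^p$, we consider the problem
\begin{equation}\label{eq:P}
\text{maximize }J(w)\quad\text{subject to}\quad \|w\|^p\in I,\quad\Psi(w)\leq\beta(\|w\|^p).\tag{P}
\end{equation}

To relax it, let $N=\{v\in\T:x_v<0\}$ and define, for $\mu\in\F$,
\[
\hJ(\mu)=\sum_{v\in\T}k\big(|x_v|,m_v^{1/p}\big)+\theta f_o,\qquad
\hP(\mu)=\sum_{v\neq o}\omega_vf_v^2+\sum_{v\in N}\sum_{n\in\N}\omega_{vn}\big(D_{v,n}(\mu)^+\big)^2 .
\]
Notice that the double sum runs only over $v\in N$. By (K3) and $\sum_v m_v\leq2$, the series defining $\hJ$ converges uniformly on $\F$. By~\eqref{eq:weights} and Fact~\ref{fact:D}, so do those defining $\hP$. Thus $\hJ$ is continuous and concave, while $\hP$ is continuous and convex. Writing $\F_I=\{\mu\in\F:f_o\in I\}$, the relaxed problem is
\begin{equation}\label{eq:R}
\text{maximize }\hJ(\mu)\quad\text{subject to}\quad \mu\in\F_I,\quad\hP(\mu)\leq\beta(f_o).\tag{R}
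\end{equation}

We say that a vector $w$ has the \emph{right sign} at $v$ if either $v\in N$ and $w_v\leq0$, or $v\notin N$ and $w_v\geq0$. We call $w$ \emph{well signed} if it has the right sign at every node. If $\|w\|^p\leq2$, we associate with $w$ the flow $\mu^w=(m,f)$ given by
\[
f_v=f_v(w),\qquad
m_v=\begin{cases}|w_v|^p&\text{if $w$ has the right sign at $v$,}\\ 0&\text{otherwise.}\end{cases}
\]
Its leaks are $\lambda_v=|w_v|^p-m_v$, and $f_o=\|w\|^p$.

\begin{lemma}[comparing vectors and flows]\label{lem:compare}
If $\|w\|^p\leq2$, then
\[
J(w)\leq\hJ(\mu^w)\qquad\text{and}\qquad\hP(\mu^w)\leq\Psi(w).
\]
Both inequalities are equalities if and only if $w$ is well signed. Moreover, every lossless flow is of the form $\mu^w$ with $w$ well signed.
\end{lemma}

\begin{proof}
By (K1), we have $k(x_v,w_v)=k(|x_v|,m_v^{1/p})$ if $w$ has the right sign at $v$ or if $x_v=0$. In the remaining case $x_vw_v<0$, so that $k(x_v,w_v)<0=k(|x_v|,m_v^{1/p})$. This proves the first inequality, and shows that it is strict exactly when $w$ has the wrong sign at a node where $x_v\neq0$.

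Let $v\in N$. If $w_v\leq0$, then $m_v=(w_v^-)^p$ and $\lambda_v=0$, whence $D_{v,n}(\mu^w)=D_{v,n}(w)$. If $w_v>0$, both of these numbers are nonpositive. Consequently
\[
\Psi(w)-\hP(\mu^w)=\sum_{v\notin N}\sum_{n\in\N}\omega_{vn}\big(D_{v,n}(w)^+\big)^2\geq0 .
\]
By Fact~\ref{fact:Psi}, this sum is positive exactly when $w$ has the wrong sign at a node outside $N$. The two criteria together give the assertion about equality.

Finally, if $\mu$ is lossless, take $w_v=-m_v^{1/p}$ for $v\in N$ and $w_v=m_v^{1/p}$ for $v\notin N$.
\end{proof}

A flow can lose mass in two ways: through a leak at some node, or by sending it to infinite depth. The next two lemmas deal with these possibilities. Given $\Lambda>0$, we call a flow \emph{$\Lambda$-optimal} if it maximizes $\hJ-\Lambda\hP$ among all flows having the same value of $f_o$.

\begin{lemma}[no leaks]\label{lem:leak}
Let $\mu$ be $\Lambda$-optimal. Then $\lambda_v=0$ at every node $v$ with $x_v\neq0$.
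\end{lemma}

\begin{proof}
Suppose that $x_v\neq0$ and $\lambda_v>0$. We modify $\mu$ by an amount $s\in(0,\lambda_v)$, distinguishing two cases.

\smallskip
\noindent\textit{Case 1: either $v\notin N$, or $D_{v,n}(\mu)\leq0$ for all $n$.} Replace $m_v$ by $m_v+s$. The result is a flow with the same $f$. By (K2), the value of $\hJ$ increases by at least $cs$, where $c>0$ does not depend on $s$. Each $D_{v,n}$ increases by $2s$, and no $D_{u,n}$ with $u\neq v$ changes. Hence $\hP$ is unchanged if $v\notin N$, and otherwise it increases by at most $4s^2\sum_n\omega_{vn}$. For small $s$ this contradicts $\Lambda$-optimality.

\smallskip
\noindent\textit{Case 2: $v\in N$ and $D_{v,n_0}(\mu)>0$ for some $n_0$.} Fix $i\geq n_0$ and replace $f_{vi}$ by $f_{vi}+s$. Then $\lambda_v$ decreases by $s$, $\lambda_{vi}$ increases by $s$, and the other leaks are unchanged. We obtain a flow $\mu_s$ with the same $m$ and the same $f_o$, and hence with the same value of $\hJ$. By~\eqref{eq:D},
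\[
D_{v,n}(\mu_s)-D_{v,n}(\mu)=
\begin{cases}-s/i&\text{if }n\leq i,\\ \ \ s&\text{if }n>i.\end{cases}
\]
The numbers $D_{vi,n}$ decrease, and no other $D_{u,n}$ changes. We apply~\eqref{eq:smooth}, using the bounds $f_{vi}\leq2$ and $D_{v,n}\leq2$. Among the nonpositive first-order terms we keep only the one with $n=n_0$. This gives
\[
\hP(\mu_s)-\hP(\mu)\leq
s\Big(4\omega_{vi}+4\sum_{n>i}\omega_{vn}-\frac2i\,\omega_{vn_0}D_{v,n_0}(\mu)\Big)+s^2 .
\]
The two positive terms in the bracket add up to $\frac{16}{3}\,4^{-i}\omega_v$. Therefore the bracket is negative when $i$ is large enough. For such an $i$ and for small $s$ we get $\hP(\mu_s)<\hP(\mu)$, which again contradicts $\Lambda$-optimality.
\end{proof}

\begin{lemma}[no escape to infinite depth]\label{lem:escape}
Let $\mu$ be $\Lambda$-optimal. Then $L_d\to0$ as $d\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $L=\lim_d L_d>0$, and fix $d$ such that
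\[
\tau:=\sum_{|v|\geq d}m_v<L .
\]
We shall find a part of the escaping mass that can be stopped at depth $d$ without increasing any of the positive numbers $D_{v,n}(\mu)$.

Call a node $vi$ \emph{blocked} if $D_{v,n}(\mu)>0$ for some $n\leq i$. If $v$ has blocked children, they are the nodes $vi$ with $i\geq n(v)$, where $n(v)$ is the least $n$ with $D_{v,n}(\mu)>0$. By~\eqref{eq:D} we have $\sum_{i\geq n(v)}f_{vi}\leq m_v$. Summing over $v$, we obtain
\begin{equation}\label{eq:blocked}
\sum\{f_b:\ b\text{ is blocked},\ |b|>d\}\leq\tau .
\end{equation}
Let $U$ be the set of nodes $u$ with $|u|\geq d$ for which there is no blocked node $b\preceq u$ with $|b|>d$. By~\eqref{eq:balance}, the nodes of a given length that extend $b$ carry a total flow of at most $f_b$. So~\eqref{eq:blocked} yields
\begin{equation}\label{eq:U}
\sum_{u\in U,\ |u|=j}f_u\geq L_j-\tau\geq L-\tau>0\qquad(j\geq d).
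\end{equation}
For $|v|\geq d$, define
\[
E_v=\lim_{j\to\infty}\ \sum\{f_u:\ u\in U,\ u\succeq v,\ |u|=j\}.
\]
The limit exists because the sums are nonincreasing in $j\geq|v|$: indeed, if $ui\in U$ and $|u|\geq d$, then $u\in U$. Clearly $0\leq E_v\leq f_v$, and $E_v=0$ if $v\notin U$. By dominated convergence and~\eqref{eq:U},
\begin{equation}\label{eq:E}
E_v=\sum_{i\in\N}E_{vi}\qquad\text{and}\qquad\sum_{|v|=d}E_v\geq L-\tau>0 .
\end{equation}

For $0<s<1$, let $\mu_s$ be obtained from $\mu$ by replacing $f_v$ with $f_v-sE_v$ at every node with $|v|>d$. By~\eqref{eq:E}, the leak $\lambda_v$ increases by $sE_v$ if $|v|=d$, and it is unchanged otherwise. Hence $\mu_s$ is a flow with the same $m$ and $f_o$ as $\mu$, and $\hJ(\mu_s)=\hJ(\mu)$.

The numbers $D_{v,n}$ with $|v|<d$ do not change. For $|v|\geq d$, formula~\eqref{eq:D} gives
\[
D_{v,n}(\mu_s)-D_{v,n}(\mu)\leq2s\sum_{i\geq n}E_{vi}\leq4s .
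\]
If $D_{v,n}(\mu)>0$, then all the nodes $vi$ with $i\geq n$ are blocked, so the sum in the middle vanishes and $D_{v,n}$ does not increase. If $D_{v,n}(\mu)\leq0$, then $\big(D_{v,n}(\mu_s)^+\big)^2\leq16s^2$. Since also $(f_v-sE_v)^2\leq f_v^2-sf_vE_v$, we conclude from~\eqref{eq:weights} that
\[
\hP(\mu_s)-\hP(\mu)\leq-s\sum_{|v|>d}\omega_vf_vE_v+8s^2 .
\]
By~\eqref{eq:E}, some node $v$ of length $d+1$ has $f_v\geq E_v>0$. Thus the right-hand side is negative for small $s$, which contradicts $\Lambda$-optimality.
\end{proof}

We can now solve problem~\eqref{eq:P}.

\begin{proposition}[existence and uniqueness]\label{prop:unique}
Assume that
\begin{equation}\label{eq:H}
\text{every maximizer $\mu$ of $\hJ$ over $\F_I$ satisfies $\hP(\mu)>\beta(f_o)$.}\tag{H}
\end{equation}
Then problem~\eqref{eq:P} has exactly one solution, and this solution is well signed.
\end{proposition}

\begin{proof}
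Choose $t\in I$ with $\beta(t)>0$. The flow with $f_o=t$ and all other entries equal to $0$ satisfies $\hP=0<\beta(t)$. So the feasible set of~\eqref{eq:R} is nonempty and compact, and~\eqref{eq:R} has a solution. Let $V$ be its optimal value. By Fact~\ref{fact:Lagrange}, there is $\Lambda\geq0$ such that
\begin{equation}\label{eq:mult}
\hJ(\mu)+\Lambda\big(\beta(f_o)-\hP(\mu)\big)\leq V\qquad\text{for all }\mu\in\F_I .
\end{equation}
If $\Lambda$ were $0$, a solution of~\eqref{eq:R} would maximize $\hJ$ over $\F_I$, contrary to~\eqref{eq:H}. Hence $\Lambda>0$. It follows from~\eqref{eq:mult} that every solution $\mu$ of~\eqref{eq:R} is $\Lambda$-optimal and satisfies
\begin{equation}\label{eq:active}
\hP(\mu)=\beta(f_o).
\end{equation}
Moreover, by Lemma~\ref{lem:compare}, if $w$ is feasible for~\eqref{eq:P}, then $\mu^w$ is feasible for~\eqref{eq:R} and
\begin{equation}\label{eq:upper}
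J(w)\leq\hJ(\mu^w)\leq V .
\end{equation}

\noindent\textit{Existence.} Let $\mu$ be a solution of~\eqref{eq:R}. By Lemma~\ref{lem:leak}, it can leak only at nodes where $x_v=0$. At all these nodes, replace $m_v$ by $m_v+\lambda_v$. This does not change $f$. It does not change $\hJ$, because $k(0,\cdot)=0$, and it does not change $\hP$, because these nodes are not in $N$. We obtain a solution of~\eqref{eq:R} without leaks, which is lossless by Lemma~\ref{lem:escape}. By Lemma~\ref{lem:compare}, it equals $\mu^w$ for a well-signed vector $w$, and this vector is feasible for~\eqref{eq:P} with $J(w)=V$. In view of~\eqref{eq:upper}, it solves~\eqref{eq:P}.

\smallskip
\noindent\textit{Uniqueness.} Let $w$ be any solution of~\eqref{eq:P}, so that $J(w)=V$. By~\eqref{eq:upper}, the flow $\mu^w$ solves~\eqref{eq:R} and $J(w)=\hJ(\mu^w)$. By~\eqref{eq:active},
\[
\beta(\|w\|^p)=\hP(\mu^w)\leq\Psi(w)\leq\beta(\|w\|^p).
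\]
Both inequalities of Lemma~\ref{lem:compare} are therefore equalities, and $w$ is well signed.

Let $w'$ be another solution. The flows $\mu^w$ and $\mu^{w'}$ solve the convex program~\eqref{eq:R}, hence so does their midpoint $\bar\mu$. All three satisfy~\eqref{eq:active}. Since $\beta$ is affine, we get
\begin{equation}\label{eq:mid}
\hP(\bar\mu)=\tfrac12\big(\hP(\mu^w)+\hP(\mu^{w'})\big).
\end{equation}
Now $\hP$ is a sum, with positive weights, of squares of nonnegative convex functions $\phi$, namely $f_v$ for $v\neq o$ and $D_{v,n}^+$ for $v\in N$. Each of them satisfies
\[
\phi(\bar\mu)^2\leq\tfrac12\big(\phi(\mu^w)^2+\phi(\mu^{w'})^2\big)-\tfrac14\big(\phi(\mu^w)-\phi(\mu^{w'})\big)^2 .
\]
So~\eqref{eq:mid} forces $\phi(\mu^w)=\phi(\mu^{w'})$ for every such $\phi$. In particular, $f_v(w)=f_v(w')$ for all $v\neq o$, and $\hP(\mu^w)=\hP(\mu^{w'})$. By~\eqref{eq:active} and the injectivity of $\beta$ on $I$, also $f_o(w)=f_o(w')$. Since
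\[
|w_v|^p=f_v(w)-\sum_{i\in\N}f_{vi}(w),
\]
we have $|w_v|=|w'_v|$ for every $v$. Both vectors are well signed, and so $w=w'$.
\end{proof}

We are ready to prove Theorem~\ref{th:B}. For $0<\eta<1/4$, define the following subsets of $\ell_p(\T)$:
\begin{equation}\label{eq:CK}
C_\eta=\big\{w:\ \|w\|^p\geq1+\eta\min\{\Psi(w),4\}\big\},\qquad
K_\eta=\big\{w:\ \|w\|^p\leq1-\eta\,\Psi(w)\big\}.
\end{equation}
By Fact~\ref{fact:Psi}, we have $\Psi(w)\leq4$ whenever $\|w\|^p\leq2$. Hence these sets satisfy the inclusions in Theorem~\ref{th:B} as soon as $\eta\leq\epsilon/4$. In particular, $C_\eta$ is not convex and $K_\eta$ is not a singleton.

\begin{theorem}[main result: the spaces $\ell_p$]\label{th:lp}
For $1<p<\infty$ and $0<\eta<1/4$, the set $C_\eta$ is Chebyshev and the set $K_\eta$ is uniquely remotal in $\ell_p(\T)$. If $p=2$ and $\eta$ is small enough, then the complement of $C_\eta$ is convex.
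\end{theorem}

\begin{proof}
\textit{Nearest points.} A point of $C_\eta$ is its own unique nearest point, so let $x\notin C_\eta$. Then $\|x\|^p<2$. If $\|w\|^p>2$, the segment $[x,w]$ contains a point $w'$ with $\|w'\|^p=2$. This point belongs to $C_\eta$ and is strictly closer to $x$ than $w$ is. Thus we need only consider points of $C_\eta$ with $\|w\|^p\leq2$. They form the feasible set of~\eqref{eq:P} for the data
\[
k=k_{\rm near},\qquad\theta=-1,\qquad I=[0,2],\qquad\beta(t)=(t-1)/\eta .
\]
For these data $J(w)=\|x\|^p-\|w-x\|^p$, so the solutions of~\eqref{eq:P} are the nearest points to $x$ in $C_\eta$. It remains to check~\eqref{eq:H}. We have
\[
\hJ(\mu)=\|x\|^p-\sum_v\big|m_v^{1/p}-|x_v|\big|^p-\Big(f_o-\sum_v m_v\Big).
\]
The only maximizer of $\hJ$ over $\F_I$ is therefore the lossless flow with $m_v=|x_v|^p$, namely $\mu^x$. Since $x$ is well signed and $x\notin C_\eta$, we get $\hP(\mu^x)=\Psi(x)>\beta(\|x\|^p)$. So Proposition~\ref{prop:unique} applies.

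\smallskip
\noindent\textit{Farthest points.} Let $x\in\ell_p(\T)$ be arbitrary, and take
\[
k=k_{\rm far},\qquad\theta=1,\qquad I=[0,2],\qquad\beta(t)=(1-t)/\eta .
\]
The feasible set of~\eqref{eq:P} is $K_\eta$, and $J(w)=\|w+x\|^p-\|x\|^p$. So the solutions of~\eqref{eq:P} are the points of $K_\eta$ farthest from $-x$. Raising $f_o$ to $2$ turns a flow with $f_o<2$ into a flow with a larger value of $\hJ$. Hence every maximizer of $\hJ$ over $\F_I$ has $f_o=2$. As $\beta(2)<0\leq\hP$, condition~\eqref{eq:H} holds, and Proposition~\ref{prop:unique} applies again.

\smallskip
\noindent\textit{Convexity of the complement.} Let $p=2$ and $\Omega=\{w:\|w\|^2\leq2\}$. The functions $w\mapsto f_v(w)$ and $w\mapsto D_{v,n}(w)$ are differentiable, and their gradients are $4$-Lipschitz and vanish at the origin. In particular, their values and gradients are bounded on $\Omega$, uniformly in $v$ and $n$. The function $t\mapsto(t^+)^2$ has a Lipschitz derivative and the weights are summable, so $\nabla\Psi$ is Lipschitz on $\Omega$. For small $\eta$, the function $\|\cdot\|^2-\eta\Psi$ is then convex on $\Omega$. The complement of $C_\eta$ is the subset of $\Omega$ where this function is less than $1$.
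\end{proof}

To obtain a single bounded set with both properties, we first work on the unit sphere and then apply a stereographic projection. This last step is a version of the inversion technique of \cite{Klee61,Asplund}.

\begin{lemma}[a subset of the sphere]\label{lem:sphere}
Let $p=2$ and
\[
S=\big\{w\in\ell_2(\T):\ \|w\|=1,\ \Psi(w)\leq\tfrac18\big\}.
\]
For every $x\neq0$, the functional $\langle x,\cdot\rangle$ attains its maximum over $S$ at exactly one point. Moreover, $\pm e_{(1)}\notin S$ and $\pm e_{(2)}\in S$.
\end{lemma}

\begin{proof}
We may assume that $\|x\|=1$. If $x\in S$, then $x$ is the unique maximizer. Otherwise, take $k(a,s)=2as$, $\theta=0$, $I=\{1\}$ and $\beta\equiv1/8$. Problem~\eqref{eq:P} consists in maximizing $2\langle x,\cdot\rangle$ over $S$. For $\mu\in\F_I$, the Cauchy--Schwarz inequality gives
\[
\hJ(\mu)=2\sum_v|x_v|\sqrt{m_v}\leq2,
\]
with equality if and only if $m_v=x_v^2$ for all $v$. In that case $\mu$ is lossless, so $\mu=\mu^x$. Since $\hP(\mu^x)=\Psi(x)>1/8$, condition~\eqref{eq:H} holds and Proposition~\ref{prop:unique} applies.

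Finally, $\Psi(\pm e_{(1)})\geq\omega_{(1)}=\frac14$, while $\Psi(e_{(2)})=\frac1{16}$ and $\Psi(-e_{(2)})=\frac1{16}+\frac1{48}=\frac1{12}$.
\end{proof}

\begin{theorem}[main result: Hilbert spaces]\label{th:hilbert}
Let $S$ be as in Lemma~\ref{lem:sphere}. Put $c=e_{(1)}$ and $\H_0=c^\perp\subset\ell_2(\T)$, and let
\[
\sigma(s)=\frac{s-\langle c,s\rangle c}{1-\langle c,s\rangle}\in\H_0\qquad(s\in S).
\]
Then $M=\sigma(S)$ is bounded and nonconvex. It is Chebyshev and uniquely remotal in every Hilbert space that contains $\H_0$ as a closed subspace.
\end{theorem}

\begin{proof}
The maximum of $\langle c,\cdot\rangle$ over $S$ is attained and $c\notin S$. Hence there is $\delta>0$ such that
\begin{equation}\label{eq:delta}
\delta\leq1-\langle c,s\rangle\leq2\qquad(s\in S).
\end{equation}
Since
\[
\|\sigma(s)\|^2=\frac{1+\langle c,s\rangle}{1-\langle c,s\rangle},
\]
the set $M$ is bounded. Also $0\notin M$, because $-c\notin S$. On the other hand, $\pm e_{(2)}=\sigma(\pm e_{(2)})\in M$. So $M$ is not convex.

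Fix $y\in\H_0$, and let $\rho$ be either the infimum or the supremum of $\|z-y\|^2-\|y\|^2$ over $z\in M$. For $s\in S$ we compute
\begin{equation}\label{eq:stereo}
\big(1-\langle c,s\rangle\big)\big(\|\sigma(s)-y\|^2-\|y\|^2-\rho\big)
=1-\rho+\big\langle(1+\rho)c-2y,\ s\big\rangle=:h(s).
\end{equation}
By~\eqref{eq:delta}, we have $\inf_S h=0$ in the first case and $\sup_S h=0$ in the second. The vector $(1+\rho)c-2y$ is not zero, since otherwise $y=0$, $\rho=-1$ and $h\equiv2$. By Lemma~\ref{lem:sphere}, applied to this vector or to its opposite, $h$ vanishes at exactly one point of $S$. By~\eqref{eq:stereo}, the point $y$ therefore has exactly one nearest point and exactly one farthest point in $M$.

Finally, let $\H\supset\H_0$ and $x\in\H$, and let $y$ be the orthogonal projection of $x$ onto $\H_0$. Then $\|x-z\|^2=\|x-y\|^2+\|y-z\|^2$ for all $z\in M$. So $x$ and $y$ have the same nearest points and the same farthest points in $M$.
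\end{proof}

Every infinite-dimensional Hilbert space contains an isometric copy of the separable space $\H_0$, so Theorem~\ref{th:A} is proved. We now return to the method of alternating projections.

\begin{proposition}[convexity and alternating projections]\label{prop:AP}
Let $B$ be a nonconvex Chebyshev subset of a Hilbert space. Then there are a closed segment $A$ meeting $B$ and a point $a_0\in A\setminus B$ such that the pair $(A,B)$ is regular and the sequence in~\eqref{eq:AP} satisfies $a_n=a_0$ for all $n$.
\end{proposition}

\begin{proof}
Choose $b,b'\in B$ and $a_0\in[b,b']\setminus B$, and let $q=P_B(a_0)$. The vectors $b-a_0$ and $b'-a_0$ point in opposite directions. Exchanging $b$ and $b'$ if necessary, we may therefore assume that $\langle b-a_0,q-a_0\rangle\leq0$. For $A=[a_0,b]$ this means that $P_A(q)=a_0$, so $a_n=a_0$ for all $n$.

The set $B$ is closed, being Chebyshev, and $A$ is compact. If $\dist(x_n,A)\to0$ and $\dist(x_n,B)\to0$, then every subsequence of $\{x_n\}$ has a cluster point in $A\cap B$. Hence the pair is regular.
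\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The implication (1)$\Rightarrow$(2) is the theorem of Bauschke and Borwein recalled in the introduction, and (2)$\Rightarrow$(1) follows from Proposition~\ref{prop:AP}. The implication (3)$\Rightarrow$(1) is the Bunt--Motzkin theorem (see, e.g., \cite{Borwein,FM}), and (1)$\Rightarrow$(3) follows from Theorem~\ref{th:A}.
\end{proof}

\section{Open Problems and Remarks}\label{sec:problems}

\noindent The known sufficient conditions for convexity must all fail for our sets, and this can be seen directly. Let $p=2$. The vectors $e_{(i)}$ tend weakly to $0$ and $\Psi(e_{(i)})=4^{-i}$. Hence $C_\eta$ contains a weakly null sequence whose norms tend to $1=\dist(0,C_\eta)$, and $C_\eta$ is neither weakly closed nor approximatively compact. The nearest point to the origin is $e_o$. In contrast, for $0<t<1$ the nearest point to $-te_o$ is well signed by Proposition~\ref{prop:unique}, so its coordinate at the root is nonpositive. Thus the metric projection onto $C_\eta$ is not even norm-to-weak continuous at the origin.

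\smallskip
The examples also bear on variational perturbations of the kind studied in \cite{DM,BDDM}. As $\eta\to0$, the sets $C_\eta$ converge in the Hausdorff sense, and hence in the Attouch--Wets sense, to $\{w:\|w\|\geq1\}$. This limit is not a Chebyshev set. So, unlike the class of closed convex sets, the class of Chebyshev subsets of $\ell_2$ is not closed for either convergence. It would be interesting to describe its closure.

\smallskip
Our proof uses the fact that the $p$-th power of the norm splits as a sum over the coordinates. We do not know whether every infinite-dimensional smooth reflexive Banach space contains a nonconvex Chebyshev set, or whether every infinite-dimensional reflexive space contains a uniquely remotal set with more than one point. In particular, the argument does not cover $L_p[0,1]$ for $p\neq2$.

\end{document}
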